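\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prob}[theo]{Problem}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\begin{document}

\title[Maximal amenable MASAs cannot be classified]{Maximal amenable MASAs of the free group factors cannot be classified}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that conjugacy by automorphisms of maximal amenable MASAs of $L(\mathbf{F}_2)$ is complete analytic, hence not Borel, and that it admits no classification by countable structures.
We also construct a maximal amenable MASA which is fixed pointwise by every automorphism preserving it.
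The same holds in every interpolated free group factor and in every free product of two separable factors of type $\mathrm{II}_1$.
\end{abstract}

\maketitle

\section{Introduction}
A non-amenable factor is often studied through its largest amenable pieces.
This line of research goes back to a question of Kadison from 1967.
It took its present shape when Popa \cite{P83} proved that the generator MASA of a free group factor is maximal amenable.
Many other maximal amenable MASAs of these factors are now known.
They include the radial MASA (Cameron--Fang--Ravichandran--White \cite{CFRW}, Wen \cite{W}), the MASAs which Shimada \cite{Shi} built from two free copies of the hyperfinite factor, and the MASAs of radial type of Boutonnet--Popa \cite{BP}.

Behind these constructions lies the problem of describing the maximal amenable MASAs up to automorphisms of the ambient factor.
Shimada \cite[Problem 3]{Shi} asked whether his examples are conjugate to one another and to the generator MASA.
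Popa \cite[Question 5.5]{P21} asked whether every maximal amenable subalgebra of a free group factor is freely complemented.

Several recent results suggest that these MASAs look very much alike.
From the solution of the Peterson--Thom conjecture \cite{Ha,BeC,BoC}, Hayes--Jekel--Kunnawalkam Elayavalli \cite{HJK} deduced that the orthogonal complement of any of them embeds in a multiple of the coarse bimodule, as it does for the generator MASA.
Boschert--Davis--Hiatt \cite{BDH} found Haar unitaries free from the known examples.
The isomorphism of the free group factors, announced by OpenAI \cite{O}, has revealed that these factors have unexpectedly many automorphisms.
By related methods, Shlyakhtenko \cite{Shl} showed that the commutator MASA of $L(\mathbf{F}_2)$ is freely complemented.

We show that, nevertheless, no classification is possible.
Conjugacy of maximal amenable MASAs of $L(\mathbf{F}_2)$ is complete analytic, so there is no Borel criterion which decides whether two of them are conjugate.
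Moreover, every Borel invariant with values in countable structures, such as countable groups or graphs, fails to separate some continuum of pairwise non-conjugate ones.
The proof does not use \cite{O}.

The model for such statements is the theorem of Foreman--Rudolph--Weiss \cite{FRW} on ergodic transformations.
The closest results for subalgebras concern Cartan subalgebras.
Speelman--Vaes \cite{SV} constructed factors in which their conjugacy is complete analytic, and Spaas \cite{Sp} proved non-classification results by countable structures.
The free group factors have no Cartan subalgebras, and a maximal amenable MASA is singular, so a different source of invariants is needed.

We write the factor as an infinite amalgamated free product of finite dimensional algebras arranged along a ray.
Our MASAs are analogues of the stabilizers of ends of the Bass--Serre tree.
The choice of an end is recorded by a sequence of projections, which we call labels.
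Maximal amenability follows quickly from a theorem of Boutonnet--Houdayer \cite{BH}.
The real task is to show that an arbitrary automorphism which matches two of the MASAs has to match their labels asymptotically.

There are two obstacles.
First, $L(\mathbf{F}_2)$ has the Haagerup property, so it has no diffuse rigid subalgebra to start from.
In the spirit of Popa \cite{P06}, we bring the MASA into the rigidity property and use only deformations which fix it pointwise.
The ray is designed so that almost centrality of a vector passes from each edge to the next one with a summable loss.
This rests on an angle estimate of the kind used for property (T) by Dymara--Januszkiewicz \cite{DJ} and Ershov--Jaikin-Zapirain \cite{EJ}.

Second, the rigid objects obtained in this way are finite dimensional, so intertwining techniques say nothing about their position.
We locate them by two direct estimates.
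One uses the free product derivation of Peterson \cite{Pe}, multiplied by a tensor adapted to the element under study.
The other uses the deformation of Ioana--Peterson--Popa \cite{IPP}.
Together they determine the position of the ray up to an error tending to zero, with no conjugating unitaries.

The plan is the following.
Section 2 contains the statement.
Section 3 constructs the MASAs and gives sufficient conditions for their conjugacy.
Section 4 proves the rigidity of the ray, Section 5 locates it, and Section 6 recovers the labels.
Section 7 completes the proof by coding trees and real sequences in the labels.

\section{Main theorem}
All von Neumann algebras have separable preduals and a fixed faithful normal tracial state $\tau$.
Inclusions are unital and trace preserving.
We write $E_C$ for the conditional expectation onto $C$ and $(C)_1$ for the unit ball of $C$.

Two subalgebras of a $\mathrm{II}_1$ factor $M$ are \textit{conjugate} if an automorphism of $M$ maps one onto the other.
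A family $(A_f)$ of subalgebras is \textit{Borel} if $f\mapsto E_{A_f}(x)\in L^2M$ is Borel for each $x\in M$.
An analytic set is \textit{complete} if every analytic set is its preimage under a Borel map.
Such a set is not Borel.
We refer to \cite{K,Hj} for descriptive set theory.

\begin{theo}
\label{main}
Let $M$ be either $L(\mathbf{F}_r)$ with $1<r\leq \infty$, or a free product of two factors of type $\mathrm{II}_1$.
There is a Borel family $(A_f)_{f\in \cF}$ of maximal amenable MASAs of $M$, indexed by a Cantor space $\cF$, with the following properties.

\textup{(1)} The set of pairs $(f,h)$ such that $A_f$ and $A_h$ are conjugate is complete analytic.

\textup{(2)} Let $\Phi$ be a Borel map from $\cF$ to the countable structures in a countable language.
Suppose that $\Phi (f)\cong \Phi (h)$ whenever $A_f$ and $A_h$ are unitarily conjugate.
Then there are continuum many $f$ for which the $A_f$ are pairwise non-conjugate and the $\Phi (f)$ are all isomorphic.

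\textup{(3)} For some $f$, every automorphism of $M$ which preserves $A_f$ is the identity on $A_f$.
\end{theo}

\begin{rema}
If $M=A*N$, then every trace preserving automorphism of $A$ extends to $M$.
By Theorem \ref{labels} below, this fails for each $A_f$.
Thus none of our MASAs is freely complemented, and none is conjugate to a generator MASA.
We make no claim about the position of the radial MASA or of the particular MASAs in \cite{Shi}.
\end{rema}

Every factor in Theorem \ref{main} has the form
\begin{equation}
\label{form}
N*_BL(\mathbf{F}_r),\qquad 1<r<\infty ,\quad \dim B<\infty .
\end{equation}
For $L(\mathbf{F}_r)$ with $r<\infty$, take $N=B=\mathbf{C}$.
For a free product $M_1*M_2$, which covers $L(\mathbf{F}_\infty )$, choose copies $B_i\subset M_i$ of the $2\times 2$ matrices.
Then $M_1*M_2=M_1*_{B_1}(B_1*B_2)*_{B_2}M_2$.
We have $B_1*B_2\cong L(\mathbf{F}_{3/2})$ by \cite{D93}, and $B_1$, $B_2$ are unitarily conjugate in this factor.
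Conjugating $M_2$ accordingly gives \eqref{form} with $N=M_1*_BM_2$.
From now on we fix $N$, $B$ and $r$.

The exact complexity of the conjugacy relation is left open.
\begin{prob}
Is isomorphism of countable graphs Borel reducible to conjugacy of maximal amenable MASAs of $L(\mathbf{F}_2)$?
\end{prob}

\section{Constructing the MASAs along a ray}
A finite dimensional algebra is called \textit{uniform} if it is of the form $M_d(\mathbf{C})\otimes \mathbf{C}^k$ and all its minimal projections have the same trace.

In a Hilbert bimodule over a finite dimensional algebra $C$, we denote by $P_C$ the orthogonal projection onto the $C$-central vectors.
It is the average of the maps $\xi \mapsto u\xi u^*$ over any compact group of unitaries generating $C$.
If $C_1$ and $C_2$ commute, then $P_{C_1\vee C_2}=P_{C_1}P_{C_2}$.

\subsection{The building block}
For $n\geq 1$, let $G_n=(\mathbf{Z}/2\mathbf{Z})^{2n}$, and let $u_t$ ($t\in G_n$) be the canonical unitaries of $L(G_n)$.
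Identify $L(G_{n+1})$ with $\ell ^\infty (J_n)$, where $J_n$ is the dual group of $G_{n+1}$.
Let $\Omega _n$ be the group of all functions from $J_n$ to $G_n$.
For $t\in G_n$ and $j\in J_n$, let $t\delta _j\in \Omega _n$ take the value $t$ at $j$ and $0$ elsewhere.
The formula
\[ t\cdot (\omega ,j)=(\omega +t\delta _j,j)\]
defines a free action of $G_n$ on $\Omega _n\times J_n$.
Using the uniform measure, set
\[ H_n:=\ell ^\infty (\Omega _n\times J_n)\rtimes G_n.\]
This algebra is uniform.
It contains $L(G_n)$ and $\ell ^\infty (\Omega _n)$, and its center contains $L(G_{n+1})$.

\begin{lemm}
\label{block}
If $\xi$ is an $\ell ^\infty (\Omega _n)$-central vector of a Hilbert $H_n$-bimodule, then
\[ \| P_{L(G_n)}\xi -P_{H_n}\xi \| \leq 2^{-n}\| \xi \| .\]
\end{lemm}
\begin{proof}
Let $e_\omega$ and $r_j$ be the minimal projections of $\ell ^\infty (\Omega _n)$ and $\ell ^\infty (J_n)$.
Set $\xi _0:=\sum _jr_j\xi r_j$ and $\xi _1:=\xi -\xi _0$.
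The vector $\xi _0$ is central for $\ell ^\infty (\Omega _n\times J_n)$, which is normalized by $G_n$.
Hence $P_{L(G_n)}\xi _0$ is $H_n$-central and equals $P_{H_n}\xi _0$.
The vector $\xi _1$ is orthogonal to the $\ell ^\infty (J_n)$-central vectors, so $P_{H_n}\xi _1=0$.
Moreover,
\[ u_t\xi _1u_t^*=\sum _{j\neq k}\sum _\omega e_{\omega +t\delta _j}r_j\, (u_t\xi u_t^*)\, r_ke_{\omega +t\delta _k}.\]
For $j\neq k$, the pair $(\omega +t\delta _j,\omega +t\delta _k)$ determines $t$.
Thus the vectors $u_t\xi _1u_t^*$ are mutually orthogonal, and their average has norm $|G_n|^{-1/2}\| \xi _1\| =2^{-n}\| \xi _1\|$.
\end{proof}

\subsection{The ambient factor}
Let $R_n=M_2(\mathbf{C})^{\otimes n}$, with the usual inclusions, and let $D_n\subset R_n$ be the diagonal.
Choose a uniform abelian algebra $Z_1$ with $\dim Z_1>1/(r-1)$.
Define inductively
\begin{align*}
K_n&:=R_n\otimes Z_n\otimes L(G_n),\\
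S_n&:=\ell ^\infty (\{ 0,1\} ^{m_n}),\quad \text{where } 2^{m_n}\geq n\dim K_n,\\
Q_n&:=R_{n+1}\otimes Z_n\otimes S_n\otimes H_n,\\
Z_{n+1}&:=Z_n\otimes S_n\otimes \ell ^\infty (\Omega _n).
\end{align*}
These algebras are uniform, and $Q_n$ contains both $K_n$ and $K_{n+1}$.
Inside $Q_n$ we have
\begin{equation}
\label{square}
E_{K_{n+1}}(x\otimes u_t)=\delta _{t,0}\, x\qquad (x\in R_n\otimes Z_n,\ t\in G_n).
\end{equation}

The sum $\sum _n(1/\dim K_n-1/\dim Q_n)$ is at most $1/\dim Z_1$.
So we may write it as $r-r_0$ with $r_0>1$.
Embed $B$ and $K_1$ in $L(\mathbf{F}_{r_0})$ and set
\[ L_1:=N*_BL(\mathbf{F}_{r_0}),\qquad L_{n+1}:=L_n*_{K_n}Q_n.\]
Let $M$ be the tracial inductive limit of the $L_n$, and set $T_n:=\bigvee _{j\geq n}Q_j$.
By associativity of amalgamated free products,
\[ M=L_n*_{K_n}T_n\qquad (n\geq 1).\]
The algebra $Z_n\otimes S_n$ is central in $Q_j$ for every $j\geq n$, hence in $T_n$.

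\begin{lemm}
The algebra $M$ is a factor isomorphic to \eqref{form}.
\end{lemm}
\begin{proof}
Suppose first that $N=B=\mathbf{C}$.
A uniform algebra $C$ has free dimension $1-1/\dim C$.
By Dykema \cite[Proposition 4.1]{D11}, if $L_n\cong L(\mathbf{F}_s)$, then $L_{n+1}$ is the interpolated free group factor with parameter $s+1/\dim K_n-1/\dim Q_n$.

The inclusion $L_n\subset L_{n+1}$ is standard in the sense of \cite[Section 4]{D93}.
Indeed, take a full matrix algebra $C$ with $K_n\subset C\subset L_n$ and a minimal projection $e\in C$.
Since $L_{n+1}=L_n*_C(C*_{K_n}Q_n)$, we have
\[ eL_{n+1}e=eL_ne*e(C*_{K_n}Q_n)e.\]
The last algebra is a finite direct sum of hyperfinite algebras and interpolated free group factors \cite[Theorem 4.4]{D11}.
Such free product inclusions and their amplifications are standard \cite[Section 4]{D93}.
The parameters converge under inductive limits of standard embeddings \cite[Proposition 4.3]{D93}, so $M\cong L(\mathbf{F}_r)$.

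In general, $M=N*_B(L(\mathbf{F}_{r_0})*_{K_1}T_1)$, and the algebra in parentheses is $L(\mathbf{F}_r)$ by the first case.
The embedding of $B$ in it is unique up to unitary conjugacy.
Finally, $M$ is a factor by \cite[Theorem 2.1]{D11}.
\end{proof}

\subsection{Labels}
Inside $M$, set
\[ A_n:=D_n\otimes Z_n,\qquad D:=\bigvee _nD_n,\qquad Z:=\bigvee _nZ_n,\qquad A^0:=D\mathbin{\bar\otimes}Z=\bigvee _nA_n.\]
Let $\cP$ be the countable set of projections $p\in \bigcup _nD_n$ with $0<\tau (p)<1/2$.
It generates $D$.
Fix pairwise disjoint infinite sets $I_p,O_p\subset \{ 2,3,\dots \}$ ($p\in \cP$) such that $p\in D_{n-1}$ for all $n\in I_p\cup O_p$.

Let $\cF$ be the space of all sequences $f=(f_n)$, indexed by $n\in \bigcup _pI_p$, where $f_n$ is a projection of $Z_{n-1}$.
With the product topology, it is a Cantor space.
We call the $f_n$ \textit{labels}.
For $f\in \cF$, define projections
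\[ b_n=b_n^f:=\begin{cases}
p\otimes f_n&(n\in I_p),\\
p\otimes 1&(n\in O_p),\\
0&(\text{otherwise}).
\end{cases}\]
Fix for each $n$ a unitary $s_n=u_t\in L(G_n)$ with $t\neq 0$, and set
\[ g_n:=1-b_n+b_ns_n,\qquad y_0:=1,\qquad y_n:=g_1g_2\cdots g_n\in L_n.\]
The unitary $g_n$ lies in the abelian subalgebra $A_n\otimes L(G_n)$ of $K_n$.
Hence the formulas
\[ \pi _f(a):=y_{n-1}ay_{n-1}^*=y_nay_n^*\qquad (a\in A_n)\]
are consistent and define a trace preserving embedding $\pi _f\colon A^0\to M$.
We set
\[ A_f:=\pi _f(A^0).\]
Since $E_{A_f}(x)=\lim _nE_{\pi _f(A_n)}(x)$, and each term depends on finitely many labels, this family is Borel.

Next, set
\[ K_n^f:=y_nK_ny_n^*=y_{n-1}K_ny_{n-1}^*,\qquad T_n^f:=y_nT_ny_n^*=y_{n-1}T_ny_{n-1}^*.\]
We have $y_n\in L_n$, and $T_n$ contains $A^0$ and all $g_j$ with $j\geq n$.
Therefore
\begin{equation}
\label{split}
M=L_n*_{K_n^f}T_n^f,\qquad A_f\subset T_{n+1}^f\subset T_n^f,\qquad \pi _f(Z_n\otimes S_n)\subset \mathcal{Z}(T_n^f).
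\end{equation}
In particular, $E_{L_n}E_{T_n^f}=E_{T_n^f}E_{L_n}=E_{K_n^f}$.

The next lemma shows how a label can be read from the edge algebras.

\begin{lemm}
\label{three}
For $n\geq 2$, the range of $E_{K_{n+1}^f}E_{K_{n-1}^f}$ commutes with $\pi _f(b_n)$ and is contained in $y_{n-1}(R_{n-1}\otimes Z_{n-1})y_{n-1}^*$.
\end{lemm}
\begin{proof}
Since $K_{n-1}^f\subset L_n$ and $K_{n+1}^f\subset T_n^f$, the map equals $E_{K_{n+1}^f}E_{K_n^f}E_{K_{n-1}^f}$.
Conjugation by $y_{n-1}^*$ turns these three algebras into $g_nK_{n+1}g_n^*$, $K_n$ and $K_{n-1}$, and turns $\pi _f(b_n)$ into $b:=b_n\in A_{n-1}$.
By \eqref{square}, $E_{K_n}(K_{n-1})=R_{n-1}\otimes Z_{n-1}$.
For $x$ in this algebra,
\[ g_n^*xg_n=(bxb+b^\perp xb^\perp )+(bxb^\perp +b^\perp xb)s_n.\]
By \eqref{square}, $E_{K_{n+1}}$ keeps only the first summand, which commutes with $g_n$.
Thus $E_{g_nK_{n+1}g_n^*}(x)=bxb+b^\perp xb^\perp$.
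\end{proof}

\begin{prop}
Each $A_f$ is a maximal amenable MASA of $M$.
\end{prop}
\begin{proof}
We use the main theorem of Boutonnet--Houdayer \cite{BH} in the following special case.
If $M=L*_KT$ with $K$ finite dimensional, and $C\subset M$ is amenable with $C\cap T$ diffuse, then $C\subset T$.
By \eqref{split}, every amenable algebra containing $A_f$ lies in $\bigcap _nT_n^f$.

Take $x\in \bigcap _nT_n^f$.
Then $E_{K_n^f}(x)=E_{L_n}(x)\to x$ in $\| \cdot \| _2$, so
\[ x_n:=E_{K_{n+1}^f}E_{K_{n-1}^f}(x)\to x.\]
Lemma \ref{three}, applied along $O_p$, shows that $x$ commutes with $\pi _f(p)$ for every $p\in \cP$.
By \eqref{split}, it also commutes with $\pi _f(Z)$.
Hence $x$ commutes with $A_f$, and $x_n$ commutes with $\pi _f(A_{n-1})$.
Since $A_{n-1}$ is maximal abelian in $R_{n-1}\otimes Z_{n-1}$, Lemma \ref{three} gives $x_n\in \pi _f(A_{n-1})$.
So $x\in A_f$.
Thus $A_f$ is maximal amenable, and in particular maximal abelian.
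\end{proof}

\subsection{Two ways of being conjugate}
\begin{lemm}
\label{inner}
Let $f,h\in \cF$.
Suppose that the projections $p\in \cP$ for which $f$ and $h$ differ somewhere on $I_p$ are mutually orthogonal, and that $\sum _{n\in I_p}\| f_n-h_n\| _2^2<\infty$ for every $p$.
Then $A_f$ and $A_h$ are unitarily conjugate.
\end{lemm}
\begin{proof}
Write $g_n,y_n$ for the unitaries associated with $f$, and $\tilde g_n,\tilde y_n$ for those associated with $h$.
For $1\leq m\leq n$, define projections
\[ c_n:=|b_n^f-b_n^h|,\qquad q_{m,n}:=\prod _{j=m+1}^n(1-c_j)\in A_n,\qquad q_m:=\lim _nq_{m,n}.\]
By the hypotheses and the Borel--Cantelli lemma, almost every point of the spectrum of $A^0$ lies in only finitely many $c_n$.
So $q_m$ increases to $1$.

We have $g_j(1-c_j)=\tilde g_j(1-c_j)$, and $g_j,\tilde g_j$ commute with $A_j$.
Induction on $n$ gives
\[ y_nq_{m,n}\tilde y_n^*=\pi _f(q_{m,n})\, y_m\tilde y_m^*.\]
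The left hand side intertwines $\pi _h$ and $\pi _f$ on $A_n$, and its right support is $\pi _h(q_{m,n})$.
Letting $n\to \infty$, we see that $v_m:=\pi _f(q_m)y_m\tilde y_m^*$ satisfies
\[ \pi _f(a)v_m=v_m\pi _h(a)\quad (a\in A^0),\qquad v_mv_m^*=\pi _f(q_m),\qquad v_m^*v_m=\pi _h(q_m).\]
With $q_0:=0$, the unitary $\sum _m\pi _f(q_m-q_{m-1})v_m$ conjugates $A_h$ onto $A_f$.
\end{proof}

We call the coordinate functions of the algebras $S_n=\ell ^\infty (\{ 0,1\} ^{m_n})$ \textit{bits}.
They form a countably infinite family of projections of $Z$.

\begin{lemm}
\label{flip}
For any set of bits, there is an automorphism $\gamma$ of $M$ which sends each bit $z$ in the set to $1-z$, fixes the other bits, preserves every $Z_n$, and satisfies $\gamma (A_f)=A_{\gamma f}$, where $(\gamma f)_n:=\gamma (f_n)$.
\end{lemm}
\begin{proof}
Flipping the chosen bits defines compatible automorphisms of all $K_n$ and $Q_n$, acting only on the tensor factors $S_j$.
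The one on $K_1$ is trivial.
Together with the identity on $L_1$, they define $\gamma$.
It preserves $A^0$ and sends the unitaries $y_n$ associated with $f$ to those associated with $\gamma f$.
\end{proof}

\section{Rigidity of the ray relative to the MASA}
Fix $f\in \cF$ and $m\geq 1$.
For $n\geq m$, set
\begin{align*}
\cK _n&:=y_n\bigl( (R_m\vee D_n)\otimes Z_n\otimes L(G_n)\bigr) y_n^*\subset K_n^f,\\
\cQ _n&:=y_n\bigl( (R_m\vee D_{n+1})\otimes Z_n\otimes S_n\otimes H_n\bigr) y_n^*\subset L_{n+1}\cap T_n^f.
\end{align*}
In the definition of $\cK _n$ we may replace $y_n$ by $y_{n-1}$, because $g_n$ belongs to the algebra being conjugated.
Hence
\[ \pi _f(A_n)\subset \cK _n,\qquad \cK _n\cup \cK _{n+1}\subset \cQ _n.\]

\begin{lemm}
\label{thread}
Let $\xi$ be an $A_f$-central vector of a Hilbert $M$-bimodule.
For $m\leq k\leq n$, we have
\[ \| P_{\cK _k}(\xi -P_{\cQ _n}\xi )\| \leq 2^{1-k}\| \xi \| .\]
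\end{lemm}
\begin{proof}
We first show that for $j\geq m$ and any $\pi _f(A_{j+1})$-central vector $\eta$,
\begin{equation}
\label{step}
\| P_{\cK _j}\eta -P_{\cQ _j}\eta \| \leq 2^{-j}\| \eta \| .
\end{equation}
After conjugating by $y_j^*$, we may assume that $y_j=1$.
Let $C_0:=(R_m\vee D_j)\otimes Z_j$.
Let $C_1\subset A_{j+1}$ be generated by $S_j$ and the diagonal of the last tensor factor of $R_{j+1}$.
The algebras $C_0$, $C_1$, $H_j$ commute with each other, and
\[ \cK _j=C_0\vee L(G_j),\qquad \cQ _j=C_0\vee C_1\vee H_j.\]
The vector $\eta$ is central for $C_1$ and for $\ell ^\infty (\Omega _j)$.
Thus
\[ (P_{\cK _j}-P_{\cQ _j})\eta =P_{C_0}P_{C_1}(P_{L(G_j)}-P_{H_j})\eta ,\]
and \eqref{step} follows from Lemma \ref{block}.

Now take $\eta :=\xi -P_{\cQ _n}\xi$.
It is $\pi _f(A_{n+1})$-central, $\| \eta \| \leq \| \xi \|$, and $P_{\cQ _n}\eta =0$.
For $k\leq j\leq n$, we have $\| P_{\cK _j}\eta \| \leq \| P_{\cQ _j}\eta \| +2^{-j}\| \xi \|$ by \eqref{step}.
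For $j<n$, we also have $\| P_{\cQ _j}\eta \| \leq \| P_{\cK _{j+1}}\eta \|$.
Adding these inequalities proves the lemma.
\end{proof}

\begin{cor}
\label{uniform}
Let $\phi _n\colon M\to M$ be unital, trace preserving, completely positive, $A_f$-bimodular maps with $\| \phi _n(x)-x\| _2\to 0$ for all $x\in M$.
Then
\[ \sup _{x\in (\cQ _n)_1}\| \phi _n(x)-x\| _2\to 0.\]
\end{cor}
\begin{proof}
Let $\xi _n$ be the cyclic unit vector of the bimodule of $\phi _n$, so that $\langle x\xi _nx',\xi _n\rangle =\tau (\phi _n(x)x')$.
Then
\[ \| \phi _n(x)-x\| _2^2\leq \| x\xi _n-\xi _nx\| ^2=2\, \mathrm{Re}\, \tau ((x-\phi _n(x))x^*).\]
In particular, $\xi _n$ is $A_f$-central.
For fixed $k$, we have $\| P_{\cK _k}\xi _n\| \to 1$, since $\cK _k$ is finite dimensional.
By Lemma \ref{thread}, $\liminf _n\| P_{\cQ _n}\xi _n\| \geq 1-2^{1-k}$.
As $k$ is arbitrary, $\| \xi _n-P_{\cQ _n}\xi _n\| \to 0$.
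Finally, $\| x\xi _n-\xi _nx\| \leq 2\| \xi _n-P_{\cQ _n}\xi _n\|$ for $x\in (\cQ _n)_1$.
\end{proof}

\section{Locating the ray}
\subsection{A deformation adapted to one element}
We begin with a general lemma on amalgamated free products.
Its second part says that an element which is orthogonal to $T$ and commutes with a fine partition in $T$ can be destroyed by a small $T$-bimodular deformation.

\begin{lemm}
\label{repel}
Let $M=L*_KT$ with $K$ uniform.
Let $S\subset T$ be a uniform abelian subalgebra, and set $\kappa :=\dim K/\dim S$.

\textup{(1)} If $l\in L$ and $E_K(l)=0$, then $\| E_{S'\cap M}(l)\| _2^2\leq \kappa \| l\| ^2$.

\textup{(2)} Let $a\in S'\cap M$ be self-adjoint, with $E_T(a)=0$ and $\| a\| _2\leq 1$.
Then there is a unital, trace preserving, completely positive, $T$-bimodular map $\phi \colon M\to M$ such that
\[ \| \phi (a)\| _2\leq 2\kappa ^{1/4},\qquad \| \phi (l)-l\| _2\leq 2\kappa ^{1/4}\| l\| \quad (l\in L).\]
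\end{lemm}
\begin{proof}
(1) Let $q$ be a minimal projection of $S$.
The minimal projections of $K$ have trace at least $1/\dim K$, so $\| E_K(q)\| \leq \kappa$.
By freeness,
\[ \| qlq\| _2^2=\tau (l^*E_K(q)lE_K(q))\leq \kappa \| l\| ^2\tau (q).\]
Summing over $q$ gives the result.

(2) Let $M_0$ be the $*$-algebra generated by $L$ and $T$.
As $K$ is finite dimensional, it is their algebraic amalgamated free product.
The maps $E_{S'\cap M}$ and $E_T$ preserve $M_0$.
So there is $a_0\in M_0$ which satisfies the same hypotheses as $a$, with $\| a-a_0\| _2\leq \kappa ^{1/4}$.

Let $\mathcal{N}:=M\mathbin{\bar\otimes}M^{\op }$, and let $\mathcal{N}_0$ be the algebraic tensor product of $M_0$ and $M_0^{\op }$.
We regard $L^2\mathcal{N}$ as an $M$-bimodule by $x\cdot \xi \cdot x':=(x\otimes x'^{\op })\xi$.
Right multiplication by an element of $\mathcal{N}$ is then a bimodule map.
The formula $\mathcal{J}(x\otimes x'^{\op }):=x'^*\otimes (x^*)^{\op }$ defines an antilinear $*$-automorphism of $\mathcal{N}$, and $\mathcal{J}(x\cdot \xi \cdot x')=x'^*\cdot \mathcal{J}\xi \cdot x^*$.

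For $C=K$ or $S$, consider the projection
\[ \Pi _C:=\int _{\mathcal{U}(C)}u\otimes (u^*)^{\op }\, du\in \mathcal{N}_0.\]
It is $\mathcal{J}$-invariant and has trace $1/\dim C$.
Left multiplication by it is $P_C$.
The vector $\omega :=(\dim K)^{1/2}\Pi _K$ is $K$-central, and the Schur orthogonality relations give
\begin{equation}
\label{omega}
\langle x\cdot \omega \cdot x',\omega \rangle =\tau (E_K(x)E_K(x'))\qquad (x,x'\in M).
\end{equation}
Let $\partial \colon M_0\to \mathcal{N}_0$ be the derivation with $\partial |_T=0$ and $\partial l=i(l\cdot \omega -\omega \cdot l)$ for $l\in L$.
It is real, that is, $\partial (x^*)=\mathcal{J}\partial x$.

Let $x=x_1\cdots x_n$ be a reduced word with $k$ letters from $L\ominus K$.
Then $\partial x$ is a sum of $2k$ terms $\pm i\, (x_1\cdots x_j)\cdot \omega \cdot (x_{j+1}\cdots x_n)$ with distinct $j$.
By \eqref{omega}, inserting $\omega$ at a given place preserves inner products of reduced words.
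Terms with different places, or coming from different alternating patterns, are orthogonal.
Hence
\begin{equation}
\label{number}
\langle \partial x,\partial x'\rangle =2k\langle x,x'\rangle \qquad (x'\in M_0).
\end{equation}

For $\xi \in \mathcal{N}_0$, we have $\langle \partial x,\xi \rangle =\langle \partial x,\xi \Pi _K\rangle$.
The vector $\xi \Pi _K$ is a finite sum of vectors $c\cdot \omega \cdot c'$ with $c,c'\in M_0$.
So this pairing vanishes on all sufficiently long reduced words $x$.
On words of bounded length it is $\| \cdot \| _2$-bounded, by \eqref{number}.
Thus $\mathcal{N}_0\subset \mathrm{dom}\, \partial ^*$.

Write $a_0=\sum _{k\geq 1}a_k$, where $a_k$ is the component with $k$ letters from $L\ominus K$.
This decomposition is $T$-bimodular and respects adjoints, so each $a_k$ is self-adjoint and commutes with $S$.
Set
\[ \eta :=\sum _k\frac{1}{2k}\partial a_k\in \mathcal{N}_0.\]
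Then $\mathcal{J}\eta =\eta$ and $\Pi _S\eta =\eta$.
By \eqref{number}, $\| \eta \| _2\leq 1$ and $\langle \partial x,\eta \rangle =\langle x,a_0\rangle$ for $x\in M_0$.

Define
\[ \delta (x):=(\partial x)\, \eta ^*\qquad (x\in M_0),\]
where the product is taken in $\mathcal{N}$.
This is a real derivation vanishing on $T$.
It is closable, because $\langle \delta x,\xi \rangle =\langle \partial x,\xi \eta \rangle$ and $\xi \eta \in \mathcal{N}_0$ for $\xi \in \mathcal{N}_0$.
For $l\in L$ and $x\in M_0$, we have
\begin{align*}
\| \delta l\| _2&\leq \| \partial l\| \, \| \eta \| _2\leq 2(\dim K)^{1/2}\| l\| ,\\
|\langle x,a_0\rangle |&=|\langle \partial x,\Pi _S\eta \rangle |=|\langle \delta x,\Pi _S\rangle |\leq (\dim S)^{-1/2}\| \delta x\| _2.
\end{align*}
The second inequality extends to the domain of the closure $\bar\delta$.

For a closable real derivation, the operators $\phi _t:=\exp (-t\delta ^*\bar\delta )$ restrict to unital, trace preserving, completely positive maps on $M$ (Sauvageot \cite{Sa}; see also \cite[Section 2]{Pe}).
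Here they fix $T$ pointwise, so they are $T$-bimodular.
The spectral theorem gives $\| \phi _t(l)-l\| _2\leq t^{1/2}\| \delta l\| _2$ and $\| \bar\delta \phi _t(x)\| _2\leq t^{-1/2}\| x\| _2$.
Since $\phi _t$ is self-adjoint on $L^2M$, we obtain
\[ \| \phi _t(l)-l\| _2\leq 2(t\dim K)^{1/2}\| l\| ,\qquad \| \phi _t(a_0)\| _2\leq (t\dim S)^{-1/2}.\]
Take $\phi :=\phi _t$ with $t=(\dim K\dim S)^{-1/2}$.
\end{proof}

\subsection{Comparing two rays}
Let $f,h\in \cF$, and let $\theta$ be an automorphism of $M$ with $\theta (A_f)=A_h$.
Set
\[ \tilde L_n:=\theta ^{-1}(L_n),\quad \tilde K_n:=\theta ^{-1}(K_n^h),\quad \tilde T_n:=\theta ^{-1}(T_n^h),\quad \tilde\pi :=\theta ^{-1}\circ \pi _h.\]
Then $M=\tilde L_n*_{\tilde K_n}\tilde T_n$ and $\tilde\pi (A^0)=A_f\subset \tilde T_n$.
The algebras $\tilde L_n$ increase and generate $M$.
The symbols $y_n$, $\cK _n$ and $\cQ _n$ still refer to $f$ and to an arbitrary fixed $m$.

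For sequences of subalgebras, we write $B_n\subset _0C_n$ if
\[ \sup _{x\in (B_n)_1}\| x-E_{C_n}(x)\| _2\to 0.\]

\begin{lemm}
\label{tail}
We have $\cQ _n\subset _0\tilde T_n$.
\end{lemm}
\begin{proof}
Take self-adjoint elements $x_n\in (\cQ _n)_1$, and set $a_n:=x_n-E_{\tilde T_n}(x_n)$.
By \eqref{split}, $x_n$ commutes with $\pi _f(S_n)$.
This algebra lies in $A_f\subset \tilde T_n$, so $a_n$ commutes with it as well.

Apply Lemma \ref{repel} (2) to $M=\tilde L_n*_{\tilde K_n}\tilde T_n$ and $S=\pi _f(S_n)$, for which $\kappa \leq 1/n$.
We obtain $\tilde T_n$-bimodular maps $\phi _n$ with $\| \phi _n(a_n)\| _2\to 0$ which converge to the identity on each $\tilde L_j$, hence on $M$.
By Corollary \ref{uniform},
\[ \| \phi _n(a_n)-a_n\| _2=\| \phi _n(x_n)-x_n\| _2\to 0.\]
Thus $\| a_n\| _2\to 0$.
\end{proof}

\begin{lemm}
\label{head}
We have $\cQ _{n-1}\subset _0\tilde L_n$.
\end{lemm}
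\begin{proof}
Give $\mathbf{C}^2$ the trace with weights $3/4$ and $1/4$, so that it contains a self-adjoint unitary $v$ with $\tau (v)=1/2$.
Set
\[ \widehat M:=M*_{\tilde K_n}(\tilde K_n\otimes \mathbf{C}^2).\]
Expanding $v=1/2+(v-1/2)$ in reduced words shows two things.
First, $v\tilde L_nv$ and $\tilde T_n$ are free over $\tilde K_n$.
So there is a trace preserving embedding $\alpha \colon M\to \widehat M$ which is the identity on $\tilde T_n$ and equals $\mathrm{Ad}\, v$ on $\tilde L_n$.
Second, $E_M\circ \alpha$ multiplies a reduced word with $k$ letters from $\tilde L_n\ominus \tilde K_n$ by $4^{-k}$.
In the same way, $E_M\circ \mathrm{Ad}\, v\circ \alpha$ multiplies a reduced word with $k$ letters from $\tilde T_n\ominus \tilde K_n$ by $4^{-k}$.
Therefore, for $x\in M$,
\begin{align}
\langle \alpha (x),x\rangle &\leq \| E_{\tilde T_n}(x)\| _2^2+\tfrac14\| x\| _2^2,\label{up}\\
\tfrac34\| x-E_{\tilde L_n}(x)\| _2&\leq \| \alpha (x)v-vx\| _2\leq 2\| x-E_{\tilde L_n}(x)\| _2.\label{both}
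\end{align}

Make $L^2\widehat M$ an $M$-bimodule by $x\cdot \xi \cdot x':=\alpha (x)\xi x'$.
The vector $1$ is $A_f$-central, and $v$ is $\tilde L_n$-central.
Set $\zeta _n:=P_{\cQ _{n-1}}1$.
We will show that $\| 2\zeta _n-v\| _2\to 0$.

\textbf{Claim 1.} We have $\limsup _n\| \zeta _n\| _2^2\leq 1/4$.

\textit{Proof of Claim 1.}
The unitaries $w_t:=y_{n-1}u_ty_{n-1}^*$ ($t\in G_{n-1}$) form a subgroup of $\mathcal{U}(\cQ _{n-1})$.
For $t\neq 0$, we have $w_t\in L_n$, and $E_{K_n^f}(w_t)=0$ by \eqref{square}.
The algebra $S:=\tilde\pi (S_n)$ lies in $A_f\subset T_n^f$ and commutes with $\tilde T_n$.
Lemma \ref{repel} (1), applied to $M=L_n*_{K_n^f}T_n^f$, gives
\[ \| E_{\tilde T_n}(w_t)\| _2^2\leq \| E_{S'\cap M}(w_t)\| _2^2\leq 1/n\qquad (t\neq 0).\]
The norm of $\zeta _n$ is at most that of the projection of $1$ onto the vectors commuting with all $w_t$.
By \eqref{up},
\[ \| \zeta _n\| _2^2\leq \frac{1}{|G_{n-1}|}\sum _t\langle \alpha (w_t),w_t\rangle \leq \frac14+\frac1n+\frac{1}{|G_{n-1}|}.\]
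This proves Claim 1.

\textbf{Claim 2.} We have $\langle \zeta _n,v\rangle \to 1/2$.

\textit{Proof of Claim 2.}
Fix $k\geq m$.
For $n>k$, Lemma \ref{thread} gives
\[ |\langle 1-\zeta _n,v\rangle |\leq \| P_{\cK _k}(1-\zeta _n)\| _2+\| v-P_{\cK _k}v\| _2\leq 2^{1-k}+\| v-P_{\cK _k}v\| _2.\]
By \eqref{both}, the last term is at most $2\sup _{w\in \mathcal{U}(\cK _k)}\| w-E_{\tilde L_n}(w)\| _2$.
This tends to $0$ as $n\to \infty$, because $\cK _k$ is finite dimensional.
Since $k$ is arbitrary and $\langle 1,v\rangle =1/2$, Claim 2 follows.

By the two claims,
\[ \| 2\zeta _n-v\| _2^2=4\| \zeta _n\| _2^2-4\, \mathrm{Re}\langle \zeta _n,v\rangle +1\to 0.\]
As $\zeta _n$ is $\cQ _{n-1}$-central, $\| \alpha (x)v-vx\| _2\leq 2\| 2\zeta _n-v\| _2$ for all $x\in (\cQ _{n-1})_1$.
Now \eqref{both} completes the proof.
\end{proof}

\begin{prop}
\label{edge}
For every $m$, we have $\cK _n\subset _0\tilde K_n$.
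\end{prop}
\begin{proof}
We have $\cK _n\subset \cQ _{n-1}\cap \cQ _n$ for $n>m$, and $E_{\tilde K_n}=E_{\tilde L_n}E_{\tilde T_n}$.
Apply Lemmas \ref{tail} and \ref{head}.
\end{proof}

\section{Recovering the labels}
\begin{theo}
\label{labels}
Let $f,h\in \cF$, and let $\theta$ be an automorphism of $M$ with $\theta (A_f)=A_h$.
Then there is a trace preserving automorphism $\vartheta$ of $Z$ such that
\[ \theta \circ \pi _f=\pi _h\circ (\id _D\otimes \vartheta )\]
and, for every $p\in \cP$,
\[ \lim _{n\in I_p,\ n\to \infty }\| \vartheta (f_n)-h_n\| _2=0.\]
\end{theo}
\begin{proof}
We keep the notation of Section 5.2.
Write $\pi :=\pi _f$, and let $\sigma :=\pi ^{-1}\circ \tilde\pi$, which is a trace preserving automorphism of $A^0$.
Replacing $(f,h,\theta )$ by $(h,f,\theta ^{-1})$ replaces $\sigma$ by $\sigma ^{-1}$.

Let $\Sigma$ be the group of all permutation matrices in $\bigcup _mR_m$.
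It normalizes $D$, acts ergodically on it, and commutes with $Z$.
For $x\in \Sigma \cap R_m$ and $n\geq m$, set $x_n:=y_nxy_n^*\in \cK _n$, where the algebras $\cK _n$ are formed with this $m$.
If $a\in A_n$, then $x_n\pi (a)x_n^*=\pi (xax^*)$.
Hence
\begin{equation}
\label{link}
\| x_n\pi (a)x_n^*-\pi (xax^*)\| _2\to 0\qquad (a\in A^0).
\end{equation}

\textbf{Claim.}
Let $x\in \Sigma$.
Let $n$ run through an infinite set, and let $e_n\in Z_{n-1}$ be projections such that $xe_n$ commutes with $b_n^f$.
Then $w_n:=x_n\pi (e_n)$ satisfies $\| [w_n,\tilde\pi (b_n^h)]\| _2\to 0$.

\textit{Proof of Claim.}
For large $n$, the element $xe_n$ commutes with $b_n^f$ and $s_n$, hence with $g_n$.
Thus
\[ w_n=y_nxe_ny_n^*=y_{n-1}xe_ny_{n-1}^*\in \cK _{n+1}\cap \cK _{n-1}.\]
By Proposition \ref{edge}, $\| w_n-E_{\tilde K_{n+1}}E_{\tilde K_{n-1}}(w_n)\| _2\to 0$.
By Lemma \ref{three} for $h$, the element $E_{\tilde K_{n+1}}E_{\tilde K_{n-1}}(w_n)$ commutes with $\tilde\pi (b_n^h)$.
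This proves the Claim.

\textbf{Step 1.} We show that $\sigma (Z)=Z$.
If $z\in Z_j$, then $\tilde\pi (z)$ commutes with $\tilde K_n$ for all $n\geq j$.
By Proposition \ref{edge}, $\| [x_n,\tilde\pi (z)]\| _2\to 0$ for every $x\in \Sigma$.
By \eqref{link}, $\sigma (z)$ commutes with $\Sigma$, so it belongs to $Z$.
Thus $\sigma (Z)\subset Z$, and equality follows by symmetry.

\textbf{Step 2.} We show that $\sigma (p)=p$ for every $p\in \cP$.
Let $x\in \Sigma$ commute with $p$, and apply the Claim along $O_p$ with $e_n=1$.
Together with \eqref{link}, it shows that $x$ commutes with $\sigma (p)$.
The group of these $x$ acts ergodically on $pD$ and on $(1-p)D$.
Hence
\[ \sigma (p)=p\otimes z_1+(1-p)\otimes z_2\]
for some projections $z_1,z_2\in Z$.
By Step 1, $E_Z(\sigma (p))=\sigma (E_Z(p))=\tau (p)$.
So $\tau (p)z_1+(1-\tau (p))z_2=\tau (p)$.
Since $0<\tau (p)<1/2$, this forces $z_2=0$ and $z_1=1$.

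We conclude that $\sigma ^{-1}=\id _D\otimes \vartheta$ for an automorphism $\vartheta$ of $Z$.
This is the first assertion.

\textbf{Step 3.} We compare the labels.
Fix $p\in \cP$.
Since $\tau (p)<1/2$, there is $x\in \Sigma$ such that $xpx^*$ is orthogonal to $p$.
Apply the Claim along $I_p$ with $e_n=1-f_n$, which is allowed because $xe_nb_n^f=b_n^fxe_n=0$.
By Step 2, $\tilde\pi (b_n^h)=\pi (p\otimes \sigma (h_n))$.
Since $w_nw_n^*=\pi (e_n)$, the Claim gives
\[ \bigl\| w_n\tilde\pi (b_n^h)w_n^*-\pi \bigl( p\otimes (1-f_n)\sigma (h_n)\bigr) \bigr\| _2\to 0.\]
For large $n$, the first of these two projections lies below $x_n\pi (p)x_n^*=\pi (xpx^*)$.
The second lies below $\pi (p)$.
They are therefore orthogonal, and $\tau ((1-f_n)\sigma (h_n))\to 0$.
By symmetry, $\tau ((1-h_n)\sigma ^{-1}(f_n))\to 0$.
The sum of these two quantities is $\| \vartheta (f_n)-h_n\| _2^2$.
\end{proof}

\section{The MASAs cannot be classified}
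We now prove the three parts of Theorem \ref{main}.
The coding in the first part uses linear equations over $\mathbf{Z}/2\mathbf{Z}$ indexed by a tree.
It is in the spirit of the group trees of Solecki \cite{So}.

\begin{proof}[Proof of Theorem \ref{main} \textup{(1)}]
The set in question is the projection, along the Polish group $\mathrm{Aut}(M)$, of the Borel set of triples $(\theta ,f,h)$ with $\theta \circ E_{A_f}=E_{A_h}\circ \theta$.
So it is analytic.
The set of non-empty trees $\cT \subset \mathbf{N}^{<\mathbf{N}}$ with an infinite branch is complete analytic \cite[27.1]{K}.
We will reduce it to conjugacy.

Enumerate the bits as $(z_s)_{s\in \mathbf{N}^{<\mathbf{N}}}$, and choose mutually orthogonal projections $p_s\in \cP$ ($s\in \mathbf{N}^{<\mathbf{N}}$).
We write $si$ for the sequence $s$ followed by $i$, and $\oplus$ for addition modulo $2$ of projections of $Z$.
For a tree $\cT$ and $\epsilon \in \{ 0,1\}$, define projections
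\[ x_s^\epsilon :=\begin{cases}
\epsilon 1&(s=\emptyset ),\\
z_s&(s\in \cT ,\ s\neq \emptyset ),\\
0&(s\notin \cT ).
\end{cases}\]
Suppose that $n\in I_{p_s}$ and $z_s\in Z_{n-1}$.
Let $i(n)$ be the largest $i\leq n$ such that $z_{sj}\in Z_{n-1}$ for all $j<i$, and set
\[ f_n^\epsilon :=x_s^\epsilon \oplus \bigoplus _{j<i(n)}x_{sj}^\epsilon .\]
Set all other labels equal to $0$.
The map $\cT \mapsto (f^0,f^1)$ is continuous, and $i(n)\to \infty$ along each $I_{p_s}$.

Suppose that $\cT$ has an infinite branch.
Let $\gamma$ be the automorphism of Lemma \ref{flip} which flips the bits $z_s$ with $s\neq \emptyset$ on the branch.
Then $\gamma (x_s^0)\oplus x_s^1$ equals $1$ if $s$ is on the branch, and $0$ otherwise.
A node on the branch has exactly one child on it, and any other node has none.
Hence, for each $s$, we have $\gamma (f_n^0)=f_n^1$ for all but finitely many $n\in I_{p_s}$.
By Lemma \ref{inner}, $\gamma (A_{f^0})=A_{\gamma f^0}$ is unitarily conjugate to $A_{f^1}$.

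Conversely, suppose that $A_{f^0}$ and $A_{f^1}$ are conjugate.
Take $\vartheta$ from Theorem \ref{labels}, and set $c_s:=\vartheta (x_s^0)\oplus x_s^1$.
Then $c_\emptyset =1$, and $c_s=0$ for $s\notin \cT$.
For each $s$,
\[ \Bigl\| c_s\oplus \bigoplus _{j<i(n)}c_{sj}\Bigr\| _2=\| \vartheta (f_n^0)-f_n^1\| _2\to 0\qquad (n\in I_{p_s},\ n\to \infty ).\]
So whenever $c_s\neq 0$, there is $j$ with $c_{sj}\neq 0$.
Starting at $\emptyset$, we obtain an infinite branch of $\cT$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} \textup{(2)}]
Fix $p\in \cP$, and write $I_p=\{ n_1<n_2<\cdots \}$.
Order the minimal projections of $Z_{n_k-1}$, and let $d_k$ be their number.
Note that $\sum _k1/d_k<\infty$.
Let $\psi (t):=\min (|t|,1)$.
For $t\in \mathbf{R}^{\mathbf{N}}$, let $f(t)_{n_k}$ be the sum of the first $\lfloor \psi (t_k)d_k\rfloor$ minimal projections, and set all other labels equal to $0$.
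The map $t\mapsto f(t)$ is Borel, and
\[ \| f(t)_{n_k}-f(t')_{n_k}\| _2^2\leq |t_k-t'_k|+1/d_k.\]
By Lemma \ref{inner}, $A_{f(t)}$ and $A_{f(t')}$ are unitarily conjugate whenever $t-t'\in \ell ^1$.

The translation action of $\ell ^1$ on $\mathbf{R}^{\mathbf{N}}$ is turbulent \cite[Proposition 3.25]{Hj}.
By Hjorth's theorem \cite[Theorem 3.18]{Hj}, a Borel map into countable structures whose isomorphism type is constant on the orbits of a turbulent action has constant isomorphism type on a comeager set.
So the structures $\Phi (f(t))$ are isomorphic for all $t$ in a comeager set $X$.

On the other hand, suppose that $A_{f(t)}$ and $A_{f(t')}$ are conjugate.
Taking traces in Theorem \ref{labels} gives
\[ \psi (t_k)-\psi (t'_k)\to 0.\]
This condition defines a Borel equivalence relation on $\mathbf{R}^{\mathbf{N}}$.
Its classes are meager, because for each $t$ and $k_0$, the set of $t'$ with $|\psi (t_k)-\psi (t'_k)|\leq 1/4$ for all $k\geq k_0$ is closed and nowhere dense.
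By the theorems of Kuratowski--Ulam and Mycielski \cite[8.41, 19.1]{K}, $X$ contains a Cantor set of pairwise inequivalent points.
The corresponding MASAs are pairwise non-conjugate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} \textup{(3)}]
Fix $p\in \cP$.
Choose $f$ so that every projection of $\bigcup _jZ_j$ occurs as $f_n$ for infinitely many $n\in I_p$.
Suppose that $\theta (A_f)=A_f$.
The automorphism $\vartheta$ given by Theorem \ref{labels} fixes each of these projections, so it is the identity.
Hence $\theta \circ \pi _f=\pi _f$.
\end{proof}

\end{document}
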